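\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[textwidth=16cm,textheight=22cm,centering]{geometry}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}\newcommand{\T}{\mathbb T}\newcommand{\E}{\mathbb E}
\newcommand{\vO}{\mathcal O}\newcommand{\vp}{\mathfrak p}\newcommand{\g}{\mathfrak g}
\newcommand{\M}{\mathcal M}\newcommand{\cN}{\mathcal N}
\newcommand{\bp}{\mathbf p}\newcommand{\bv}{\mathbf v}\newcommand{\bw}{\mathbf w}
\newcommand{\by}{\mathbf y}\newcommand{\bz}{\mathbf z}
\newcommand{\Ad}{\operatorname{Ad}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Mixing of discrete horospheres in every rank]{Power-saving mixing of discrete horospheres in every rank, and long twists for $\mathrm{GL}_2\times\mathrm{GL}_1$}
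\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Take the rational points of a given denominator on an expanding abelian horosphere in a congruence quotient of any rank, and match them by arbitrary linear automorphisms modulo that denominator. We show that the resulting tuples equidistribute jointly, with a power saving, unless the quotient of two of the automorphisms has small height. For $\mathrm{SL}_2$ over a number field this is the split case of the mixing conjecture of Michel and Venkatesh, for shifts of large height. It gives a power saving in the second moment of $L(1/2,\pi\otimes\chi)$ twisted by any residue class of large height. The proof combines a Bessel inequality for sheared orbits with the polynomial complexity of unipotent flows.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Statement of the Main Results}

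The subconvex bounds for $L(1/2,\pi\otimes\chi)$ of Michel--Venkatesh \cite{MV} and Wu \cite{Wu} come from a unipotent translate of the diagonal torus of $\mathrm{GL}_2$. Over $\Q$, the middle of this translate is the discrete horocycle $\{(x+i)/q: x\bmod q\}$. Amplification leads to the joint distribution of $(x+i)/q$ and $(bx+i)/q$, where $b$ is a ratio of small primes modulo $q$. The spectral estimates for it deteriorate with the height of $b$, and give nothing for a typical $b$. The mixing conjecture \cite{MV0} predicts that the two points are nevertheless independent. We prove this with a power saving, for a large class of groups and for arbitrary linear maps in place of $b$.

Let $\mathbf G$ be a simply connected, almost $\Q$-simple group, and $\mathbf P$ a proper parabolic $\Q$-subgroup with abelian unipotent radical $\mathbf U$. Let $\Gamma$ be a congruence subgroup. Put $G=\mathbf G(\R)$ and $X=\Gamma\backslash G$, with its invariant probability measure. Let $V=\operatorname{Lie}\mathbf U(\R)$, of dimension $d$, and write $n(v)=\exp v$. The center of a Levi factor of $\mathbf P(\R)$ contains a one-parameter group $(g_T)_{T>0}$ with
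$$g_T^{-1}n(v)g_T=n(Tv).$$
Fix a lattice $\Lambda\subset V$ with $n(\Lambda)\subset\Gamma$. Put $\T=V/\Lambda$ and
$$p_N(\xi)=\Gamma n(\xi)g_N\in X,\qquad \xi\in\T .$$

A \emph{grid of mesh $1/N$} is a lattice $L\supset\Lambda$ with a basis $e_1,\dots,e_d$ such that $(Ne_1,\dots,Ne_d)$ lies in a fixed compact set of bases of $V$. An element $\alpha\in\T$ is \emph{$s$-rational} if
$$\operatorname{dist}(q\alpha,0)\le s/N\quad\text{for some integer }1\le q\le s .$$
An automorphism $h$ of the finite group $A=L/\Lambda$ is \emph{$s$-rational} if $he_1,\dots,he_d$ all are. For a function $f$ on $X$, let $\|f\|$ be the sum of its sup norm and its Lipschitz constant.

\begin{theorem}\label{Main}
For any $k\ge1$ and $\eta>0$ there is $\delta>0$ with the following property. Let $L$ be a grid of mesh $1/N$. Let $h_1,\dots,h_k$ be automorphisms of $A=L/\Lambda$ such that no $h_ih_j^{-1}$ with $i\ne j$ is $N^\eta$-rational. Then, for all $\alpha_i\in\T$ and all bounded Lipschitz functions $f_i$,
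$$\frac1{|A|}\sum_{x\in A}\prod_{i=1}^kf_i\big(p_N(h_ix+\alpha_i)\big)=\prod_{i=1}^k\int_Xf_i+O\Big(N^{-\delta}\prod_{i=1}^k\|f_i\|\Big).$$
The implied constant does not depend on $N$, $L$, $h_i$, $\alpha_i$ or $f_i$.
\end{theorem}

For example, take $\mathbf G=\mathrm{SL}_{d+1}$ and $L=q^{-1}\Z^d$. Then $p_q(x/q)$ is the lattice
$$\{(u,u_0)\in\Z^d\times\Z: u_0\equiv u\cdot x \bmod q\},$$
rescaled to covolume one. The lattices attached to $x$ and $hx$ are thus asymptotically independent, for every $q$ and every $h\in\mathrm{GL}_d(\Z/q\Z)$ which is not $q^\eta$-rational. The theorem also covers all maximal parabolics of $\mathrm{SL}_n$, the Siegel parabolic of $\mathrm{Sp}_{2n}$, and the stabilizer of an isotropic line in a spin group, over any number field.

We return to $L$-functions. Let $F$ be a number field with ring of integers $\vO$, and fix a Euclidean norm on $F_\infty=F\otimes\R$. For a prime ideal $\vp$, let $\mathcal F_\vp$ be the set of unitary Hecke characters of finite conductor $\vp$, with the Plancherel measure $d\chi$. Fix $\Phi=\prod_{v\mid\infty}\Phi_v\in C_c^\infty(F_\infty^\times)$, with Mellin transform $\widehat\Phi$.

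\begin{theorem}\label{Moment}
Let $\pi_1,\pi_2$ be unitary cuspidal representations of $\mathrm{GL}_2(\A_F)$, and let $\eta>0$. There is $\delta>0$ with the following property. Let $\vp$ be a prime of norm $Q$ and $b\in(\vO/\vp)^\times$. Suppose that $\mu\equiv b\nu\bmod\vp$ has no nonzero solution $(\mu,\nu)\in\vO^2$ with $|\mu|,|\nu|\le Q^\eta$. Then
$$\int_{\mathcal F_\vp}L(1/2,\pi_1\otimes\chi)\,\overline{L(1/2,\pi_2\otimes\chi)}\,\chi_\vp(b)\,|\widehat\Phi(\chi_\infty)|^2\,d\chi\ \ll_{\pi_1,\pi_2,\Phi,\eta}\ Q^{1-\delta}.$$
\end{theorem}

\begin{remark}
The weighted family has mass $\asymp Q$, and Cauchy--Schwarz gives only $Q\log Q$. For small $\eta$ the hypothesis excludes $O(Q^{2\eta[F:\Q]})$ classes $b$. These are the short twists used in amplification, where there is in general a main term. The Ramanujan--Petersson conjecture is not assumed.
\end{remark}

\begin{remark}
The closest earlier work is that of Blomer and Michel \cite{BM}, for $\mathrm{SL}_2(\Z)$, two factors and prime $q$. For a typical shift they save a power of $\log q$, under the Ramanujan--Petersson conjecture. The classification of joinings by Einsiedler and Lindenstrauss \cite{EL} gives statements of this kind without a rate. For non-split tori see \cite{Kh,BBK}. We know of no published power saving for a typical shift, and of no rate for general $h$ in higher rank.
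\end{remark}

\begin{remark}
The exponents $\delta$ are very small, and we do not compute them. We do not treat non-split tori, or automorphisms of height $N^{o(1)}$. Theorem \ref{Moment} includes a smooth average of bounded length over $\chi|\cdot|^{it}$. It does not improve the subconvex exponent for an individual $L(1/2,\pi\otimes\chi)$.
\end{remark}

\subsection{Plan of the Paper}

Section 2 collects standard estimates and two algebraic lemmas. Section 3 explains the method, and reduces an effective joining theorem for continuous horospheres to four lemmas. Section 4 proves the two local ones. Section 5 proves the other two and deduces Theorem \ref{Main}. Section 6 proves Theorem \ref{Moment}.

\section{Some Preliminaries}

\subsection{Notations and Conventions}

We view $\mathbf G$ as a matrix group over $\Q$. There is a grading $\g=\g_{-1}\oplus\g_0\oplus\g_1$ with $\g_1=V$, and $\Ad(g_T^{-1})$ acts on $\g_i$ by $T^i$. Every simple ideal of $\g$ meets $V$ nontrivially. Fix a Euclidean norm for which the grading is orthogonal. It defines a left invariant metric on $G$, hence a metric on $X$. Tuples carry the maximum norm, and $G$ acts diagonally on $X^m$. The torus $\T$ has measure one, and $\E$ denotes an average.

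Right translation by $n(v)$ has Lipschitz constant $O(1+|v|^2)$. We have
\begin{equation}\label{flow}
p_R(\xi)n(v)=p_R(\xi+v/R),\qquad p_R(\xi)g_S=p_{RS}(\xi).
\end{equation}
The function $\operatorname{inj}(\Gamma g)=\frac12\inf_{\gamma\ne1}\operatorname{dist}(\gamma g,g)$ is $1$-Lipschitz. Put $X_\rho=\{\operatorname{inj}\ge\rho\}$. Comparing volumes, $X_\rho$ has a $\tau$-dense subset of size $O(\tau^{-\dim G})$ whenever $\tau\le\rho\le1$.

A subset of $\T$ is \emph{$s$-separated} if no difference of two distinct elements is $s$-rational. If $\alpha$ is $s$-rational and $\alpha'$ is $s'$-rational, then $\alpha\pm\alpha'$ is $2ss'$-rational. If $j\ne0$ is an integer and one of $\alpha,j\alpha$ is $s$-rational, then the other is $|j|s$-rational.

We always suppose that $N$ is large and $\eta<1/2$. In Sections 3 to 5 test functions are real, which is no loss by linearity.

\subsection{Decay of Matrix Coefficients}

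\begin{lemma}\label{Std}
There is $0<c\le1/2$ such that, for all bounded Lipschitz $f,f'$ and all $R\ge1$,
\begin{gather}
\operatorname{vol}(X\setminus X_\rho)\ll\rho^c,\label{cusp}\\
\int_Xf(xn(v))f'(x)\,dx=\int f\int f'+O\big((1+|v|)^{-c}\|f\|\|f'\|\big),\label{mix}\\
\int_\T f(p_R(\xi))\,d\xi=\int f+O(R^{-c}\|f\|).\label{horo}
\end{gather}
\end{lemma}

These are standard. The first is reduction theory \cite[\S5]{KM2}. The second follows from the spectral gap \cite{Cl}, as in \cite[\S3]{KM2}. The third follows from exponential mixing by thickening \cite[\S2.4]{KM1}. One passes from Sobolev to Lipschitz norms by convolution, at the cost of decreasing $c$.

The set $X\setminus X_\rho$ has a majorant of norm $O(1/\rho)$ and integral $O(\rho^c)$, namely a cutoff applied to $\operatorname{inj}$. We call it the \emph{cusp majorant}.

\subsection{The Shearing Polynomial}

For $w\in\g$ and $r\in V$, let $Q_w(r)$ be the $V$-component of $\Ad(n(-r))w$. It is linear in $w$ and has degree at most two in $r$.

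\begin{lemma}\label{Shear}
For $w\ne0$, the set $\{r\in V:|r|\le1,\ |Q_w(r)|\le\lambda\}$ has measure $O((\lambda/|w|)^{1/2})$.
\end{lemma}

\begin{proof}
Suppose $Q_w=0$. Then $\Ad(g)w\in\g_{-1}\oplus\g_0$ for $g\in\bar P\,n(V)$, where $\bar P$ is the opposite parabolic. By Zariski density this holds for all $g$. So $w$ generates an ideal not meeting $V$, and $w=0$. Hence in general $Q_w$ has a coefficient of size $\gg|w|$. Now apply the Remez inequality in degree two.
\end{proof}

\subsection{A Closing Lemma}

\begin{lemma}\label{Closing}
There are a constant $C$ and a proper Zariski closed subset $Z\subset G$, stable under left and right multiplication by all $n(v)$ and $g_T$, with the following property. Let $H$ be large, let $\gamma_1,\gamma_2\in\Gamma$ have entries at most $H$, and let $\alpha$ lie in a fixed bounded subset of $V$. Suppose that $\gamma_1\notin Z$ and that, as matrices,
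$$|\gamma_2-n(\alpha)\gamma_1n(-\alpha)|\le\lambda\le H^{-C}.$$
Then $\operatorname{dist}(q\alpha,\Lambda)\le H^C\lambda$ for some integer $1\le q\le H^C$.
\end{lemma}

\begin{proof}
Let $\mathbf P_0\subset\mathbf P$ be a minimal parabolic $\Q$-subgroup, with unipotent radical $\mathbf N_0\supset\mathbf U$. It contains the $g_T$. Let $\Delta(g)$ be the determinant of $\Ad(g^{-1}):\mathfrak n_0\to\g/\mathfrak p_0$ in rational bases. This polynomial is invariant under $\mathbf N_0$ on both sides, and $\{\Delta\ne0\}$ is the big Bruhat cell $\mathbf N_0w_0\mathbf P_0$. Put $Z=\{\Delta=0\}$.

Let $\beta(g)\in\mathbf N_0$ be the first Bruhat coordinate. It is a rational polynomial map divided by a power of $\Delta$, and it satisfies
$$\beta(n(\alpha)\gamma_1n(-\alpha))=n(\alpha)\beta(\gamma_1).$$

The values of $\Delta$ on $\Gamma$ have bounded denominators, and $\Delta(\gamma_2)-\Delta(\gamma_1)\ll H^{O(1)}\lambda$. So $\Delta(\gamma_2)=\Delta(\gamma_1)$, and this number has absolute value $\gg1$. Therefore
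$$n(\alpha)=\beta(\gamma_2)\beta(\gamma_1)^{-1}+O(H^{O(1)}\lambda).$$
The main term lies in $\mathbf N_0(\Q)$ and has denominator at most $H^{O(1)}$. Apply the logarithm, which is polynomial on $\mathbf N_0$, and then a rational projection onto $V$.
\end{proof}

\section{Outline of the Proof}

The first step concerns the continuous horosphere.

\begin{proposition}\label{Join}
For any $m\ge1$ and $\eta>0$ there is $\delta>0$ such that, for every $N^\eta$-separated set $\{\alpha_1,\dots,\alpha_m\}\subset\T$ of size $m$,
$$\int_\T\prod_{l=1}^mf_l(p_N(\xi+\alpha_l))\,d\xi=\prod_l\int f_l+O\Big(N^{-\delta}\prod_l\|f_l\|\Big).$$
\end{proposition}

The second step is the following strengthening of Theorem \ref{Main}, which is its case $m=1$.

\begin{proposition}\label{Cluster}
For any $k,m\ge1$ and $\eta>0$ there is $\delta>0$ with the following property. Let $h_1,\dots,h_k$ be as in Theorem \ref{Main}, and let $\mathcal A_1,\dots,\mathcal A_k\subset\T$ be $N^\eta$-separated sets of size at most $m$. If all $\|f_{i,\alpha}\|\le1$, then
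$$\E_{x\in A}\prod_{i=1}^k\prod_{\alpha\in\mathcal A_i}f_{i,\alpha}(p_N(h_ix+\alpha))=\prod_{i,\alpha}\int f_{i,\alpha}+O(N^{-\delta}).$$
\end{proposition}

Here is the idea of the second step. Shift $x$ by $jh_1^{-1}e$, where $e\in L$ is short and $1\le j\le J$. The first factor follows a unipotent orbit. As a sequence in $j$ it is therefore close to one of only $J^{O(1)}$ patterns. The other factors are translated by amounts which are far from rational, so by induction they behave like independent random variables. Such variables are unlikely to correlate with any one of $J^{O(1)}$ given patterns.

For the first step, suppose that the correlation is large. Two nearby pieces of the horosphere in $X^m$ differ, after expansion, by a shear which fixes the first coordinate. Bessel's inequality says that few different shears can correlate with the same first coordinate. So the pieces which carry the correlation hardly branch at any scale. Many of them are then extremely close to one another, which Lemma \ref{Closing} forbids.

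\begin{remark}
The second step adapts Sarnak's deduction of M\"obius disjointness from Chowla's conjecture \cite{Sa}. Shearing is due to Ratner \cite{Ra}, and the qualitative form of Proposition \ref{Join} belongs to her theory. Polynomial rates are proved for $\mathrm{SL}_2\times\mathrm{SL}_2$ in \cite{LMW}, and a proof for more $\mathrm{SL}_2$ factors is sketched in \cite{LMY}. Both rest on projection theorems, which we do not use. Our count across scales is related to the entropy argument of \cite{MT} and the exponential drift of \cite{BQ}. Section \ref{Discrete} uses a device of Venkatesh \cite{V}.
\end{remark}

We now set up the proof of Proposition \ref{Join}, by induction on $m$. The case $m=1$ is \eqref{horo}. Let $m\ge2$, and let $\delta'$ be an exponent valid for fewer factors. By multilinearity and induction we may suppose $\int f_l=0$ and $\|f_l\|\le1$ for all $l$. Put
$$f=f_1\otimes\dots\otimes f_m,\qquad \bp_R(\xi)=(p_R(\xi+\alpha_l))_l\in X^m .$$
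Since we may change the sign of $f_1$, it suffices to rule out
\begin{equation}\label{bad}
\int_\T f(\bp_N(\xi))\,d\xi\ge\epsilon:=N^{-\delta}.
\end{equation}

Let $C_0$ be a large constant depending only on $\mathbf G$. We choose $\sigma>0$ small in terms of $m,\eta,\delta',c,C_0$, and then $\delta$ small in terms of $\sigma$. Put
$$S=N^\sigma,\qquad W=S^{(8dm+15)/c},\qquad \rho=\epsilon^{2/c},\qquad T_j=W^3S^j,\qquad R_j=N/T_j .$$
We may assume $S\ge\rho^{-3}$. Let $j_0$ be the least index with $R_{j_0}\le N^{\eta/C_0}$. Then $j_0\le1/\sigma$ and $R_{j_0}\ge N^{\eta/2C_0}$. From now on $0\le j\le j_0$, and exponents denoted by $C$ do not depend on $\sigma$ or $\delta$.

For a function $\Psi$ on $X^m$ define
$$\M\Psi(\by)=\E_{t\in V,\,|t|\le W}\ \Psi(\by\, n(t)).$$
A \emph{shear} is a vector $\bv\in\{0\}\times V^{m-1}$ with $|\bv|\le S^3$. We call $\by\in X^m$ \emph{rigid} if every set of shears, pairwise at distance at least $\epsilon^{-3/c}$, which all satisfy $\M f(\by\,n(\bv))\ge\epsilon/4$, has at most $32\epsilon^{-2}$ elements.

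\begin{lemma}\label{SetE}
Assume \eqref{bad}. There is $E\subset\T$ of measure at least $\epsilon/4$ such that, for all $\xi\in E$ and all $j$:
\begin{enumerate}
\item[(a)] $\M f(\bp_N(\xi))\ge\epsilon/2$, and $\bp_N(\xi)$ is rigid;
\item[(b)] $\bp_{R_j}(\xi)\in X_\rho^m$;
\item[(c)] $D_j(\xi)=\{r\in V:|r|\le\rho^2,\ \xi+r/R_j\in E\}$ has measure $\gg\epsilon^2\rho^{2d}$.
\end{enumerate}
\end{lemma}

Put $\Omega_\tau=\exp\{w\in\g:|w|\le\tau\}$ and $B_\tau=\{1\}\times\Omega_\tau^{m-1}\subset G^m$. A \emph{$\tau$-tube} is a set $\bz B_\tau\Omega_\rho$, where $\bz\in X^m$ and $\Omega_\rho$ acts diagonally. Let $\cN_j(\tau)$ be the least number of $\tau$-tubes covering $\bp_{R_j}(E)$.

\begin{lemma}\label{Branch}
We have $\cN_j(1/T_j)\ll\epsilon^{-C}\cN_j(8S^2/T_j)$.
\end{lemma}

\begin{lemma}\label{Pull}
For $j<j_0$ we have $\cN_{j+1}(8S^2/T_{j+1})\ll\epsilon^{-C}\cN_j(1/T_j)$.
\end{lemma}

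\begin{lemma}\label{Thin}
Let $R=R_{j_0}$. The set of $\xi\in\T$ for which $\bp_R(\xi)$ lies in a given $(1/T_{j_0})$-tube has measure $O(R^{-c/2})$.
\end{lemma}

These lemmas imply Proposition \ref{Join}. Indeed, covering $X_\rho^m$ by balls of radius $1/(10T_0)$ gives $\cN_0(1/T_0)\ll W^{3m\dim G}$. Applying Lemmas \ref{Pull} and \ref{Branch} alternately, and then Lemma \ref{Thin}, we get
$$\epsilon/4\le\operatorname{meas}E\ll R_{j_0}^{-c/2}\,\cN_{j_0}(1/T_{j_0})\ll N^{-c\eta/4C_0}\,W^{3m\dim G}\,\epsilon^{-2C/\sigma}.$$
This is false when $\sigma$, and then $\delta$, are small enough.

\section{Choice of $E$ and Local Estimation}

\subsection{Bessel's Inequality}

For a shear $\bv$ put $\Psi_\bv(\by)=\prod_{l\ge2}f_l(y_ln(v_l))$. Call $\by$ \emph{typical} if
\begin{equation}\label{typ}
\Big|\M(\Psi_\bv\Psi_{\bv'})(\by)-\int_{X^m}\Psi_\bv\Psi_{\bv'}\Big|\le\frac1S\qquad\text{for all shears }\bv,\bv'.
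\end{equation}

\begin{lemma}\label{Typ}
The set of $\xi$ for which $\bp_N(\xi)$ is not typical has measure $O(1/S)$.
\end{lemma}

\begin{proof}
Since $n(V)$ is abelian, the left side of \eqref{typ} is $O(1)$-Lipschitz in $(\bv,\bv')$. So it suffices to have the bound $1/(2S)$ on a net of $O(S^{8dm})$ pairs.

Fix a pair, and put $\Theta=\Psi_\bv\Psi_{\bv'}-\int\Psi_\bv\Psi_{\bv'}$. The function $\Psi_\bv\Psi_{\bv'}$ is a tensor product of $m-1$ functions, each bounded by $1$ and of norm $O(S^6)$. Let $|t|,|t'|\le W$. The induction hypothesis, followed by \eqref{mix} in each coordinate, gives
$$\int_\T\Theta(\bp_N(\xi)n(t))\,\Theta(\bp_N(\xi)n(t'))\,d\xi\ll S^{12}(1+|t-t'|)^{-c}+W^{2m}N^{-\delta'}.$$
Average over $t,t'$, apply Chebyshev's inequality, and sum over the net. The exceptional set has measure
$$\ll S^{8dm+2}\big(S^{12}W^{-c}+W^{2m}N^{-\delta'}\big)\ll1/S.\qedhere$$
\end{proof}

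\begin{lemma}\label{Bessel}
Typical points are rigid.
\end{lemma}

\begin{proof}
Let $\bv_1,\dots,\bv_K$ be shears as in the definition of rigidity. A shear does not move the first coordinate, so
$$f(\by\,n(\bv_a)n(t))=f_1(y_1n(t))\,\Psi_{\bv_a}(\by\,n(t)).$$
Average over $a$ and $t$, and remove $f_1$ by Cauchy--Schwarz. This gives
$$\frac{\epsilon^2}{16}\le\frac1{K^2}\sum_{a,b}\M(\Psi_{\bv_a}\Psi_{\bv_b})(\by).$$
For $a\ne b$, some coordinate of $\bv_a-\bv_b$ has norm at least $\epsilon^{-3/c}$. As $\int f_l=0$, \eqref{mix} gives $\int\Psi_{\bv_a}\Psi_{\bv_b}\ll\epsilon^3$. By \eqref{typ} the right side is at most $1/K+O(\epsilon^3)$. Hence $K\le32\epsilon^{-2}$.
\end{proof}

\subsection{Proof of Lemma \ref{SetE}}

By \eqref{flow} and translation invariance, \eqref{bad} holds with $\M f$ in place of $f$. Hence $\M f(\bp_N(\xi))\ge\epsilon/2$ on a set of measure at least $\epsilon/2$.

Remove the $\xi$ for which $\bp_N(\xi)$ is not typical, and those violating (b). By Lemma \ref{Typ}, and by \eqref{horo} applied to the cusp majorant, we remove measure
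$$\ll 1/S+\rho^c+\rho^{-1}R_{j_0}^{-c}\ll\epsilon^2 .$$
The remaining set satisfies (a), by Lemma \ref{Bessel}, and (b).

A basis of $\Lambda$ defines dyadic partitions of $\T$. Let $\mathcal Q_j$ be the coarsest one whose cells have diameter at most $\rho^2/R_j$. For $j=0,1,\dots,j_0$ in this order, delete the cells of $\mathcal Q_j$ in which the current set has density less than $\epsilon^2$. Each step removes measure at most $\epsilon^2$. Later steps delete unions of cells of $\mathcal Q_j$, so they do not change the density in a surviving cell. The final set $E$ therefore satisfies (c), and has measure at least $\epsilon/4$.\qed

\subsection{Proof of Lemma \ref{Branch}}

In this subsection a factor $O(\lambda)$ denotes an element of $G^m$ at distance $O(\lambda)$ from the identity. If $\ell\in\exp\g_0$ is within $O(\rho)$ of the identity and acts diagonally, then
\begin{equation}\label{stable}
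|\M f(\by\,\ell\, O(\lambda))-\M f(\by)|\ll\rho+W^2\lambda .
\end{equation}
Indeed $\M f$ is $O(W^2)$-Lipschitz. Moreover $\ell\,n(t)=n(\Ad(\ell)t)\,\ell$, and $\Ad(\ell)$ changes the ball $|t|\le W$ by a proportion $O(\rho)$.

Write $R=R_j$ and $T=T_j$, and fix a tube $\bz B_{8S^2/T}\Omega_\rho$. Let $\mathcal W$ be the set of $\bw\in\{0\}\times\g^{m-1}$ with $|\bw|\le8S^2/T$ such that $\bz\exp(\bw)\Omega_\rho$ meets $\bp_R(E)$. Put
$$\kappa=\epsilon^2\rho^{2d},\qquad K=\lceil\epsilon^{-3}/\kappa\rceil,\qquad K_0=2\epsilon^{-3/c},\qquad K_1=K_0K^4\kappa^{-2}\epsilon^{-1}.$$
We claim that $\mathcal W$ does not contain $K$ points pairwise $K_1/T$ apart. Granting this, $\mathcal W$ is covered by $O(\epsilon^{-C})$ balls of radius $1/(2T)$. Each ball gives one $(1/T)$-tube, and the lemma follows.

Suppose that $\bw_1,\dots,\bw_K$ contradict the claim. Choose $\xi_a\in E$ and $\omega_a\in\Omega_\rho$ with
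$$\bp_R(\xi_a)=\bz\exp(\bw_a)\,\omega_a .$$
For $r'\in D_j(\xi_a)$ write
$$\omega_an(r')=n(r)\,\ell_a\,\bar n_a,\qquad \ell_a\in\exp\g_0,\quad\bar n_a\in\exp\g_{-1},$$
all three factors being within $O(\rho)$ of the identity. The map $r'\mapsto r$ has derivative $1+O(\rho)$. Its image $D_a$ is thus a subset of the unit ball, of measure $\gg\kappa$.

Apply $Q$ to tuples coordinatewise. By Lemma \ref{Shear}, the set of $r$ in the unit ball for which
$$T|Q_{\bw_a}(r)-Q_{\bw_b}(r)|\le K_0\quad\text{for some }a\ne b$$
has measure $\ll K^2(K_0/K_1)^{1/2}=\kappa\epsilon^{1/2}$. So some $r$ outside this set belongs to $\gg\kappa K\ge\epsilon^{-3}$ of the sets $D_a$. Fix this $r$. Keep only these indices $a$, and suppose that $1$ is among them.

For each such $a$, with $r'$ the preimage of $r$, put
$$\by_a=\bp_N(\xi_a+r'/R)=\bz\exp(\bw_a)\,n(r)\,\ell_a\bar n_a\,g_T\ \in\bp_N(E).$$
For small $w$ we have $\exp(w)n(r)=n(r)\,n\big(Q_w(r)+O(|w|^2)\big)\exp(w')$, with $w'\in\g_{-1}\oplus\g_0$ and $|w'|\ll|w|$. Move $g_T$ to the left. This multiplies $\g_1$ by $T$, fixes $\g_0$, and divides $\g_{-1}$ by $T$. We obtain
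$$\by_a=\bz\,n(r)g_T\;n(TQ_{\bw_a}(r))\;\ell_a\;O(S^4/T).$$
Comparing with $a=1$,
$$\by_a=\by_1\,n(\bv_a)\,\ell_1^{-1}\ell_a\,O(S^8/T),\qquad \bv_a=\Ad(\ell_1^{-1})\big(TQ_{\bw_a}(r)-TQ_{\bw_1}(r)\big).$$
Here we used $|\bv_a|\ll S^2$ to move an error term past $n(\bv_a)$.

The $\bv_a$ are shears, pairwise at distance at least $K_0/2=\epsilon^{-3/c}$. Since $T\ge W^3$, Lemma \ref{SetE}(a) and \eqref{stable} give
$$\M f(\by_1n(\bv_a))\ge\epsilon/2-O(\rho+S^8/W)\ge\epsilon/4 .$$
There are $\gg\epsilon^{-3}$ indices $a$. This contradicts the rigidity of $\by_1$.\qed

\section{Global Estimation}

\subsection{Proof of Lemma \ref{Pull}}

Put $R=R_{j+1}$, $\tau=1/T_j$, $\tau'=S\tau=S^2/T_{j+1}$ and $D=(m-1)\dim G$. Note that $\tau'\le\rho^2$. We use three elementary facts.
\begin{itemize}
\item For small $\lambda,\lambda'$ we have $B_\lambda B_{\lambda'}\subset B_{2(\lambda+\lambda')}$.
\item For $\omega\in\Omega_{2\rho}$ we have $\omega B_\lambda\omega^{-1}\subset B_{2\lambda}$.
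\item In the coordinates $\omega\beta$, with $\omega$ diagonal and $\beta\in\{1\}\times G^{m-1}$, the Haar measure of $G^m$ is $d\omega\,d\beta$.
\end{itemize}

Choose a maximal family $\xi_1,\dots,\xi_M\in E$ for which the sets $\bp_R(\xi_a)\Omega_{3\rho^2}B_{\tau'}$ are disjoint. By maximality, the tubes $\bp_R(\xi_a)B_{8\tau'}\Omega_\rho$ cover $\bp_R(E)$. So it suffices to bound $M$.

Let $\bar\Omega=\exp\{w\in\g_{-1}\oplus\g_0:|w|\le\rho^2\}$, and put
$$\mathcal Y=\bigcup_{a\le M}\bp_R(\xi_a)\;n(D_{j+1}(\xi_a))\;\bar\Omega\,B_{\tau'} .$$
The union is disjoint. Parts (b) and (c) of Lemma \ref{SetE} give
$$\operatorname{vol}\mathcal Y\gg M\epsilon^2\rho^{2\dim G}\tau'^{D}.$$

On the other hand, \eqref{flow} and $g_S^{-1}\bar\Omega g_S\subset\bar\Omega$ give
$$\mathcal Yg_S\subset\bp_{R_j}(E)\;\bar\Omega\;g_S^{-1}B_{\tau'}g_S .$$
Cover $\bp_{R_j}(E)$ by $\cN_j(\tau)$ tubes $\bz B_\tau\Omega_\rho$. Since $B_{2\tau}\subset g_S^{-1}B_{2\tau'}g_S$, we have
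$$\bz B_\tau\Omega_\rho\bar\Omega\;g_S^{-1}B_{\tau'}g_S\ \subset\ \bz\,\Omega_{2\rho}B_{2\tau}\;g_S^{-1}B_{\tau'}g_S\ \subset\ \bz\,\Omega_{2\rho}\;g_S^{-1}B_{6\tau'}g_S .$$
Conjugation preserves Haar measure, so the last set has volume $O(\tau'^D)$. As $\operatorname{vol}(\mathcal Yg_S)=\operatorname{vol}\mathcal Y$, we conclude that $M\ll\epsilon^{-2}\rho^{-2\dim G}\cN_j(\tau)$.\qed

\subsection{Proof of Lemma \ref{Thin}}

Lift all elements of $\T$ to a bounded subset of $V$. Fix $\xi_0$ in the set in question, and let $\xi$ be any other element of it. By the definition of a tube,
$$p_R(\xi+\alpha_l)=p_R(\xi_0+\alpha_l)\,u_l\qquad(l=1,2),$$
with $u_1\in\Omega_1$ and $\operatorname{dist}(u_1,u_2)\ll R/N$. Hence
$$\gamma_l=n(\xi_0+\alpha_l)\,g_Ru_lg_R^{-1}\,n(-\xi-\alpha_l)\in\Gamma .$$
These matrices have entries at most $R^{O(1)}$. With $\alpha=\alpha_2-\alpha_1$ they satisfy
$$|\gamma_2-n(\alpha)\gamma_1n(-\alpha)|\le R^{O(1)}/N .$$

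If $u_1\notin Z$ then $\gamma_1\notin Z$. For $C_0$ large, Lemma \ref{Closing} then shows that $\alpha$ is $R^{C_0}$-rational. This is excluded, because $R^{C_0}\le N^\eta$. Therefore
$$p_R(\xi+\alpha_1)\in p_R(\xi_0+\alpha_1)(Z\cap\Omega_1).$$
Since $Z$ is a proper algebraic subset, the $\lambda$-neighbourhood of the right side has volume $O(\lambda)$, uniformly in $\xi_0$. Applying \eqref{horo} to a Lipschitz majorant, such $\xi$ have measure $O(\lambda+\lambda^{-1}R^{-c})$. Take $\lambda=R^{-c/2}$.\qed

\medskip
This completes the proof of Proposition \ref{Join}. The parameters of Section 3 are no longer in force.

\subsection{From the Horosphere to the Grid}\label{Discrete}

We prove Proposition \ref{Cluster} for $k=1$. We may take $h_1=1$. Put
$$\Theta(\xi)=\prod_{\alpha\in\mathcal A_1}f_{1,\alpha}(p_N(\xi+\alpha))-\prod_\alpha\int f_{1,\alpha},\qquad \Theta_J(\xi)=\E_{1\le j\le J}\,\Theta(\xi+je_1).$$
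These two functions have the same average over $A$. We have $|Ne_1|\asymp1$. So \eqref{flow}, Proposition \ref{Join} and \eqref{mix} give, for some $\delta_0>0$,
$$\int_\T\Theta_J^2\ll J^{-c}+J^{2m}N^{-\delta_0}.$$

The function $\Theta_J$ is $O(N)$-Lipschitz. For small $\lambda$, the balls of radius $\lambda/N$ about the points of $A$ are disjoint and have total measure $\asymp\lambda^d$. Hence
$$\E_{x\in A}\,\Theta(x)\ll\lambda+\lambda^{-d/2}\big(J^{-c}+J^{2m}N^{-\delta_0}\big)^{1/2}.$$
Take $J$ to be a small power of $N$, and $1/\lambda$ a small power of $J$.\qed

\subsection{Removing One Automorphism}

Let $k\ge2$. Assume Proposition \ref{Cluster} for $k-1$, for all $m$ and $\eta$. Put
$$\Theta(x)=\prod_{\alpha\in\mathcal A_1}f_{1,\alpha}(p_N(h_1x+\alpha)),\qquad
\Psi(x)=\prod_{i\ge2}\prod_{\alpha\in\mathcal A_i}f_{i,\alpha}(p_N(h_ix+\alpha))-\prod_{i\ge2}\prod_{\alpha\in\mathcal A_i}\int f_{i,\alpha}.$$
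By the case $k=1$, it suffices to bound $\E_x\Theta(x)\Psi(x)$ by a negative power of $N$.

\subsubsection*{Choice of a direction}
Put $s=N^{\eta/8d}$, and $e(t)=\sum_lt^{l-1}e_l$ for integers $1\le t\le dk$. Fix $i\ge2$, and suppose that $h_ih_1^{-1}e(t)$ is $s^4$-rational for $d$ values of $t$. Inverting a Vandermonde matrix, every $h_ih_1^{-1}e_l$ is then $O(s^{4d})$-rational. This contradicts the hypothesis, as $s^{4d}=N^{\eta/2}$.

We can therefore choose $e=e(t)$ such that, with $x_0=h_1^{-1}e$,
$$\beta_i=h_ix_0\ \text{ is not $s^4$-rational, for every }i\ge2 .$$

\subsubsection*{Independence of the shifts of $\Psi$}
Let $J\le s$. Given $i\ge2$ and $\alpha,\alpha'\in\mathcal A_i$, there is at most one integer $|j|\le J$ for which $\alpha-\alpha'+j\beta_i$ is $s$-rational. Otherwise $\beta_i$ would be $4s^3$-rational.

These exceptional $j$ form a symmetric set of size at most $km^2$. Colour $\{1,\dots,J\}$ greedily with $km^2+1$ colours, so that two distinct integers of one colour never differ by an exceptional $j$. As $j$ runs over one colour class, the sets $\mathcal A_i+j\beta_i$ are disjoint, and their union is $s$-separated.

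Put $r=6m\dim G$, and let $j_1,\dots,j_{2r}$ have the same colour. Expand $\prod_a\Psi(x+j_ax_0)$. To each term apply the induction hypothesis for $h_2,\dots,h_k$, with $2rm$ and $\eta/8d$ in place of $m$ and $\eta$. The main terms are those of independent variables indexed by the distinct values of the $j_a$, and each variable has mean zero. So if some value occurs exactly once, then
$$\E_x\prod_{a=1}^{2r}\Psi(x+j_ax_0)\ll N^{-\delta_1},$$
where $\delta_1>0$ does not depend on $J$. Only $O(J^r)$ tuples have no such value. Summing over the colours, we get for all real $|c_j|\le1$
\begin{equation}\label{moment}
\E_x\Big|\frac1J\sum_{j\le J}c_j\Psi(x+jx_0)\Big|^{2r}\ll J^{-r}+N^{-\delta_1}.
\end{equation}

\subsubsection*{The patterns of $\Theta$}
Let $y_\alpha=p_N(h_1x+\alpha)$. By \eqref{flow},
$$\Theta(x+jx_0)=\prod_{\alpha\in\mathcal A_1}f_{1,\alpha}\big(y_\alpha\,n(jNe)\big),\qquad |Ne|\ll1 .$$
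For $j\le J$ this is an $O(J^2)$-Lipschitz function of $(y_\alpha)$.

Take a $J^{-3}$-dense subset of $X_{1/J}$. It yields a set $\mathcal C$ of $O(J^{3m\dim G})=O(J^{r/2})$ sequences $(c_j)$, bounded by $1$, with the following property. If all $y_\alpha$ lie in $X_{1/J}$, then $(\Theta(x+jx_0))_{j\le J}$ is uniformly within $O(1/J)$ of a member of $\mathcal C$. By the case $k=1$ applied to the cusp majorant, the remaining $x$ have proportion $O(J^{-c}+JN^{-\delta_2})$ for some $\delta_2>0$.

Average over the shifts $x\mapsto x+jx_0$. Bound the maximum over $\mathcal C$ by the $\ell^{2r}$ norm, and use \eqref{moment}:
\begin{align*}
\E_x\Theta(x)\Psi(x)&\ll J^{-c}+JN^{-\delta_2}+\E_x\max_{(c_j)\in\mathcal C}\Big|\frac1J\sum_{j\le J}c_j\Psi(x+jx_0)\Big|\\
&\ll J^{-c}+JN^{-\delta_2}+\Big(J^{r/2}\big(J^{-r}+N^{-\delta_1}\big)\Big)^{1/2r}.
\end{align*}
Take $J$ to be a small power of $N$. This proves Proposition \ref{Cluster}, and with it Theorem \ref{Main}.\qed

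\section{Application to $\mathrm{GL}_2\times\mathrm{GL}_1$}

We prove Theorem \ref{Moment}. Put $d=[F:\Q]$ and $N=Q^{1/d}$. We may suppose $Q$ large, so that all fixed data are unramified at $\vp$. Write
$$a(y)=\begin{pmatrix}y&\\&1\end{pmatrix},\qquad n(x)=\begin{pmatrix}1&x\\&1\end{pmatrix},\qquad w=\begin{pmatrix}&-1\\1&\end{pmatrix}.$$
The exponent $\theta=7/64$ is admissible towards Ramanujan--Petersson \cite{BB}.

\subsection{Reduction to a Period}

Let $\varphi_i\in\pi_i$ be the smooth pure tensor whose Whittaker function $W_i$ is as follows. At infinity, $W_{i,\infty}(a(y))=\Phi(y)$. At each finite place it is the new vector, translated and scaled so that its zeta integral against unramified characters is the local $L$-factor.

Let $T=\varpi_\vp^{-1}\in F_\vp$ and $\phi_i(y)=\varphi_i(a(y)n(T))$. The Fourier transform of $\phi_i$ on $F^\times\backslash\A^\times$ is supported on characters of conductor dividing $\vp$. We use the local computation in \cite[\S4.2]{Wu}.
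\begin{itemize}
\item For $\chi\in\mathcal F_\vp$ the transform is $L(1/2,\pi_i\otimes\chi)\widehat\Phi(\chi_\infty)$ times a Gauss sum. The Gauss sum has modulus $Q^{1/2}/(Q-1)$ and does not depend on $i$.
\item For unramified $\chi$ the local integral at $\vp$ is $O(Q^{\theta-1/2})$.
\end{itemize}
By Plancherel's formula, it suffices to show that
\begin{equation}\label{goal}
\int_{F^\times\backslash\A^\times}|I(y)|\,d^\times y\ll Q^{-\delta},\qquad I(y)=\E_{u\in\vO_\vp^\times}\ \phi_1(yu)\overline{\phi_2(yub)} .
\end{equation}

At $\vp$ we have $wn(T)\in T\,a(-T^{-2})\,n(T)\,\mathrm{GL}_2(\vO_\vp)$. Left invariance under $w$ therefore gives
$$\phi_i(y)=\omega_i(yT)\,(w.\varphi_i)\big(a(y^{-1})a(-T^{-2})n(T)\big),$$
where $\omega_i$ is the central character. This exchanges the ranges $|y|_\A\le1/Q$ and $|y|_\A\ge1/Q$. It replaces $b$ by $b^{-1}$, which satisfies the same hypothesis. So it suffices to treat $|y|_\A\ge1/Q$, for any fixed smooth pure tensors $\varphi_i$.

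Modulo $F^\times\vO_\vp^\times$, write $y=y_0Y^{-1}$. Here $0<Y\le N$ is embedded diagonally in $F_\infty$, and $y_0$ lies in a fixed compact set of ideles of norm one, with $y_{0,\vp}=1$. Choose a fixed ideal $\mathfrak a$ such that all $a(y_0).\varphi_i$ have principal level $\mathfrak a$. We take
$$\mathbf G=\operatorname{Res}_{F/\Q}\mathrm{SL}_2,\qquad\Gamma=\Gamma(\mathfrak a),\qquad\Lambda=\mathfrak a,\qquad L=\mathfrak a\vp^{-1},\qquad f_i(g)=\varphi_i(g\,a(y_0)).$$
The $f_i$ are cusp forms on $X$. They have mean zero, and their derivatives are bounded uniformly in $y_0$.

For $u\in\vO_\vp^\times$ choose $x\in L$ with $x+uT\in\vO_\vp$. Left invariance under $n(x)$ shows that $\phi_i(yu)=f_i(p_Y(x))$, up to a factor of modulus one independent of $u$. Adding the term $x=0$, we get
\begin{equation}\label{IY}
I(y)\ll|\Sigma(Y)|+Q^{-1}\min(1,Y),\qquad \Sigma(Y)=\E_{x\in A}\,f_1(p_Y(x))\overline{f_2(p_Y(bx))}.
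\end{equation}

\subsection{The Central Range}

The lattice $NL$ has covolume $\asymp1$. Its nonzero vectors have length $\gg1$, because the product of their conjugates is $\gg1$. By Mahler's criterion $L$ is a grid of mesh $1/N$. All conjugates of $e_1$ have size $\asymp1/N$, and $m_0=[L:\vO e_1]\ll1$.

Suppose that $be_1$ is $s$-rational. Then $qbe_1\equiv e'\bmod\Lambda$, with $1\le q\le s$, $e'\in L$ and $|e'|\le s/N$. Write $m_0e'=\mu e_1$, so that $\mu\in\vO$ and $|\mu|\ll s$. Since $e_1$ generates $A\cong\vO/\vp$, we get $\mu\equiv b\,m_0q\bmod\vp$. The hypothesis forces $s\gg Q^\eta$. The same holds for $b^{-1}$.

Theorem \ref{Main} therefore applies to $h_1=1$ and $h_2=b$, with some exponent $\delta_0$. Put $\kappa=\delta_0/4$. We have $p_Y(x)=p_N(x)g_{Y/N}$, and translation by $g_{Y/N}$ multiplies norms by at most $N/Y$. Hence
\begin{equation}\label{central}
\Sigma(Y)\ll N^{-\delta_0/2}\qquad\text{for }N^{1-\kappa}\le Y\le N .
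\end{equation}

\subsection{The Remaining Range}

Let $Y<N^{1-\kappa}$. The Whittaker expansion gives
$$|\Sigma(Y)|\le\sum_{\mu\equiv b\nu\ (\vp)}|c_1(\mu)c_2(\nu)|,\qquad c_i(\mu)=W_i(a(\mu y)),$$
where $\mu,\nu$ run over the nonzero elements of a fixed fractional ideal $\mathfrak b$. For any $B\ge0$ and small $\varepsilon>0$ we have
\begin{equation}\label{coef}
c_i(\mu)\ll_B(|\mu|/Y)^{-B},\qquad \sum_\mu|c_i(\mu)|^4\ll_\varepsilon Y^{-d(1-\varepsilon)} .
\end{equation}

The first bound is integration by parts on $\T$. For the second, majorize each archimedean factor of $|W_i(a(t))|$ by a multiple of $|t|_v^{3/8}(1+|t|_v)^{-10}$, and call the resulting function $W_i^*(t)$. It varies by bounded factors on a fixed neighbourhood of $1$ in $\A^\times$. So the sum is
$$\ll|y|_\A^{1-\varepsilon}\int_{\A^\times}W_i^*(t)^4\,|t|_\A^{\varepsilon-1}\,d^\times t .$$
Every local integral converges. At an unramified place it equals
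$$1+|\lambda_i(v)|^4q_v^{-1-\varepsilon}+O(q_v^{8\theta-2}).$$
The product converges, by $\theta<1/8$ and Rankin--Selberg theory for the adjoint lift \cite{GJ}. This proves \eqref{coef}.

Every solution of the congruence has $\max(|\mu|,|\nu|)\gg Q^\eta$. If $Y\le Q^{\eta/2}$, the first bound in \eqref{coef} therefore gives $\Sigma(Y)\ll YQ^{-2}$.

Otherwise, with negligible error, we restrict to $|\mu|,|\nu|\le Y'=YQ^\varepsilon$. For small $\varepsilon$ we have $Y'\le N^{1-\kappa/2}$. Nonzero elements of $\mathfrak b\vp$ have length $\gg N$, so each of $\mu,\nu$ now determines the other.

The solutions in $\mathfrak b^2$ form a lattice of covolume $\asymp Q$ and first minimum $\gg Q^\eta$. It is an $\vO$-module of rank two. Hence its first $d$ successive minima are comparable, and so are its last $d$. The number of nonzero solutions in our range is thus
$$\ll(Y'/Q^\eta)^d+Y'^{2d}/Q\ll Y'^d\big(Q^{-\eta}+Q^{-\kappa/2}\big).$$
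H\"older's inequality with exponents $2,4,4$, together with \eqref{coef}, gives
$$\Sigma(Y)\ll Q^{O(\varepsilon)}\big(Q^{-\eta}+Q^{-\kappa/2}\big)^{1/2}.$$

Insert these bounds and \eqref{central} into \eqref{IY}. Integrating over $y_0$ and against $dY/Y$ costs at most a factor $\log Q$. This proves \eqref{goal}, and Theorem \ref{Moment}.\qed

\end{document}
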